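\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ft}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{set}[thm]{Setting}
\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}\def\bM{\mathbb{M}}\def\bV{\mathbb{V}}\def\bE{\mathbb{E}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}
\def\pH{{}^p\mathcal{H}}\def\cHom{\mathcal{H}om}
\def\fin{\mathrm{fin}}\def\iso{\mathrm{iso}}\def\sm{\mathrm{sm}}\def\st{\mathrm{st}}
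\def\GL{\mathrm{GL}}\def\DR{\mathrm{DR}}\def\Log{\mathrm{Log}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Perv}{Perv}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\length}{length}

\title{Normality of connected monodromy groups\\ on arbitrary abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a semisimple family of perverse sheaves on a complex abelian scheme $\cA\to X$. Twisting the fibers by a torsion character $\chi$ and taking cohomology gives a local system on a finite cover of $X$. We determine its connected monodromy group for all $\chi$ outside finitely many cosets of proper subtori. It is always the same normal subgroup of the generic convolution group of $K$, namely the kernel of the action on isotrivial objects. The main step is a theorem of the fixed part for non-constant abelian schemes, which answers a question of H.~Liu.

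For a constant abelian scheme we treat all characters and drop semisimplicity. The connected monodromy group is then normal for a Zariski open set of characters. This fails for the full monodromy group, which we compute for very general characters.
\end{abstract}

\section{Introduction}
\subsection{Background}
A family of subvarieties of an abelian variety gives infinitely many local systems, since the cohomology of the fibers can be twisted by any character of the fundamental group. Lawrence and Sawin \cite{LS} control the monodromy of these local systems by the Tannakian groups of Kr\"amer and Weissauer \cite{KW}. They deduce the Shafarevich conjecture for hypersurfaces in abelian varieties. Javanpeykar, Kr\"amer, Lehn and Maculan \cite{JKLM} extend the monodromy theorem to subvarieties of high codimension.

In these works the ambient abelian variety does not move. This excludes curves in their Jacobians, theta divisors, and Fano surfaces of cubic threefolds. For some such families, big monodromy has been extracted from the derivative of the period map. Landesman, Litt and Sawin \cite{LLS} do so for curves, and Kr\"amer, Litt and Maculan \cite{KLM} for versal families of Fano surfaces. As \cite[Sec.~1.3]{KLM} points out, the known comparison theorems do not apply there, because the Albanese scheme is not constant. We prove a comparison theorem for every abelian scheme.

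\subsection{Convolution groups and monodromy groups}
\begin{set}\label{set}
Let $X$ be a smooth connected complex algebraic variety, and let $\cA\to X$ be an abelian scheme. Fix a very general point $o\in X$. Put
\[A=\cA_o,\qquad \Gamma=\pi_1(X,o),\qquad \Lambda=H_1(A,\Z),\qquad T=\Hom(\Lambda,\C^\times).\]
\end{set}
A \emph{family} is an object $K\in D^b_c(\cA,\C)$ whose fibers $K_x$ are perverse. We allow ourselves to shrink $X$ (Section \ref{sec:families}). A \emph{cover} is a connected finite \'etale cover of a dense open subset of $X$. Under fiberwise convolution, $K$ generates a Tannakian category $\langle K\rangle$. Its group $G(K)$ is the \emph{generic convolution group}. It contains the convolution group $G(K_o)$ of the fiber.

Let $\chi\in T$ have a stabilizer $\Gamma_\chi$ of finite index in $\Gamma$. This holds if $\chi$ is torsion or if $\cA$ is constant. Over the corresponding cover $X_\chi$, the rank one local system $L_\chi$ on $A$ extends uniquely to one on the abelian scheme that is trivial along the zero section. Thus $\Gamma_\chi$ acts on
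\[V_\chi(K):=H^0(A,K_o\otimes L_\chi).\]
Let $\Mon(K,\chi)$ be the Zariski closure of its image. Let $V_\chi(K)^{\fin}$ be the space of vectors with finite orbit, that is, the invariants of $\Mon(K,\chi)^\circ$.

A subset of $T$ is \emph{thin} if it lies in a finite union of cosets of proper subtori. A statement holds for \emph{most} $\chi$ if it holds outside a thin set. For most $\chi$ the functor $V_\chi$ is a fiber functor on $\langle K\rangle$, and then $\Mon(K,\chi)\subset G(K)$.

For constant $\cA$, two lower bounds are known. The results \cite[Thm.~4.7]{LS} and \cite[Thm.~4.10]{JKLM} concern families whose fibers have an essentially simple convolution group. For general groups, Liu proves the following analog of Andr\'e's normality theorem \cite{And}.

\begin{ft}[{\cite[Thm.~1.3.3, Thm.~5.3.1]{Liu}}]\label{ft:Liu}
Let $K$ be a semisimple $\ell$-adic family on a constant abelian scheme. Then $\Mon(K,\chi)$ is normal in $G(K)$ for all $\ell$-adic characters $\chi$ outside a countable union of strict Zariski closed subsets.
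\end{ft}

Liu deduces this from a theorem of the fixed part \cite[Thm.~1.3.5]{Liu}, proved by pushing forward along $A\times X\to A$. Right after stating it, he asks for an analog on non-constant abelian schemes.

\subsection{Statements}
On a suitable cover, $\cA$ has a largest constant abelian subscheme, which does not grow on further covers. Denote its fiber by $A_0$.

\begin{df}
A semisimple family is \emph{isotrivial} if, on some cover, it is a direct sum of translates, by sections of $\cA$, of pullbacks of perverse sheaves on $A_0$. For a semisimple family $K$, let $K^{\iso}$ be the sum of its isotrivial simple subobjects. Let $N(K)$ be the kernel of the action of $G(K)$ on the isotrivial objects of $\langle K\rangle$.
\end{df}

\begin{thm}\label{thm:main}
Let $K$ be a semisimple family on an arbitrary abelian scheme. Then for most torsion characters $\chi$,
\[\Mon(K,\chi)^\circ=N(K).\]
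In particular, this group is \emph{normal} in $G(K)$ and independent of $\chi$.
\end{thm}

It follows from our answer to Liu's question.

\begin{thm}[Fixed part]\label{thm:fixed}
Let $K$ be a semisimple family on an arbitrary abelian scheme. Then $V_\chi(K)^{\fin}=V_\chi(K^{\iso})$ for most torsion characters $\chi$.
\end{thm}

\begin{cor}\label{cor:big}
Let $K$ be a semisimple family, and let $G^*$ be the derived group of $G(K_o)^\circ$.
\begin{enumerate}
\item If $A_0=0$, then $\Mon(K,\chi)\supset G^*$ for most torsion $\chi$.
\item Let $K=\C_Y[d]$, where $Y\subset\cA$ is a closed subvariety, smooth over $X$ with connected fibers of dimension $d$. Assume that $G^*$ is almost simple and acts irreducibly. Assume that on no cover is $Y$ a translate of a constant subvariety of $A_0$. Then $\Mon(K,\chi)^\circ=G^*$ for most torsion $\chi$.
\end{enumerate}
\end{cor}

So the computations of $G^*$ in \cite{LS,JKLM} give big monodromy on moving abelian varieties too. For Fano surfaces one has $G^*=E_6$ by \cite{Kra}. Hence every non-isotrivial family of smooth cubic threefolds, even over a curve, gives connected monodromy group $E_6$ for most torsion characters. The versal case is due to \cite{KLM}.

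On constant abelian schemes we sharpen Fact \ref{ft:Liu} further. For a linear algebraic group $H$, let $H^+$ be the subgroup generated by its unipotent elements. It is closed, connected and normal, and $H^\circ/H^+$ is a torus.

\begin{thm}\label{thm:constant}
Let $K$ be any family on $A\times X$, semisimple or not. Let $C(K)$ be the kernel of the action of $G(K)$ on the objects of $\langle K\rangle$ that are pulled back from $A$.
\begin{enumerate}
\item For most $\chi\in T$, one has $C(K)^+\subset\Mon(K,\chi)\subset C(K)$, and $\Mon(K,\chi)^\circ$ is normal in $G(K)$.
\item Outside a countable union of thin sets, $\Mon(K,\chi)=C(K)$.
\end{enumerate}
\end{thm}

\begin{rk}
\begin{enumerate}
\item Identity components are needed: the full group $\Mon(K,\chi)$ may be non-normal for every torsion $\chi$ (Example \ref{eg:dihedral}). Likewise, finite orbits cannot be replaced by invariants in Theorem \ref{thm:fixed} (Example \ref{eg:invariants}).
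\item Suppose that every finite index subgroup of $\Gamma$ acts irreducibly on $\Lambda_\Q$. Then Theorems \ref{thm:main} and \ref{thm:fixed} have only finitely many exceptions. Indeed, the Zariski closure of the set of exceptions is $\Gamma$-stable, and it is a finite union of cosets of proper subtori by \cite{Laur}.
\item The results apply to $\bar\Q_\ell$-sheaves over any algebraically closed field of characteristic zero, which is the setting of \cite{Liu}. One descends to a countable field, embeds it in $\C$, and chooses $\bar\Q_\ell\cong\C$. The comparison functor of \cite[6.1]{BBD} is fully faithful and preserves simple perverse sheaves, so the groups do not change. A thin set lies in finitely many sets $\{\chi(\lambda)=c\}$ with $\lambda\ne0$, and these are strict closed conditions on $\ell$-adic characters. Thus Theorem \ref{thm:constant} contains Fact \ref{ft:Liu}.
\item We do not treat non-semisimple families on non-constant abelian schemes. The thin set in Theorem \ref{thm:main} is not made explicit.
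\end{enumerate}
\end{rk}

We outline the proof of Theorem \ref{thm:fixed}. The spaces $V_\chi(K)$ form a $\Gamma$-equivariant vector bundle on an open subset of $T$. Suppose first that $K$ underlies a mixed Hodge module. A vector with finite orbit has constant Hodge components, and this condition is analytic in $\chi$. So finite orbits at a dense set of torsion points produce $\Gamma$-invariant meromorphic tensors on $T$. For simple non-isotrivial $\cA$, we show that such tensors are algebraic on the moduli space of flat line bundles (Proposition \ref{pp:rigid}). The Fourier--Mukai transform then turns them into morphisms of perverse sheaves. This step is analogous to the polynomiality of invariant tensors in Teichm\"uller dynamics \cite{EFW}.

A general semisimple $K$ is degenerated to a Hodge module, and the mixed case is applied to the infinitesimal neighborhoods of the limit. The use of such neighborhoods follows \cite{ES,BBT}. The degeneration is not needed when $K$ is of geometric origin.

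\subsection*{Notation and conventions}
Sheaves have complex coefficients and are constructible for algebraic stratifications. Reductive groups may be disconnected. The compact torus of unitary characters is $T_c\subset T$. A subtorus of $T$ is \emph{linear} if it consists of the characters of a quotient abelian variety of $A$. The skyscraper sheaf along a point or a section $s$ is $\delta_s$. A perverse sheaf on an abelian variety is \emph{punctual} if its support is finite, \emph{smooth} if it is a shifted local system on the whole variety, and \emph{negligible} if its Euler characteristic is zero. We apply these words to families through their fibers.

\section{Recollections on Kr\"amer--Weissauer theory}
\subsection{Families}\label{sec:families}
After shrinking $X$, a constructible complex on $\cA$ is constructible for a stratification that is topologically locally trivial over $X$. We always shrink in this way. Monodromy groups do not change, since a dense open subset of $X$ surjects on $\pi_1(X)$. The base point $o$ may be moved by parallel transport, and we keep it inside the countably many open sets that occur.

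With this convention, $K$ is a family exactly when $K[\dim X]$ is perverse. Families up to shrinking form an abelian category whose objects have finite length. Semisimplicity refers to this category and is preserved by covers. The fiber of a simple family is semisimple, and $\Gamma$ permutes its isotypic components transitively, by Clifford's theorem. So its simple summands are all negligible or all non-negligible.

\subsection{Generic vanishing}
\begin{ft}[{\cite[Thm.~1.1, Sec.~2]{KW}, \cite{Sch}}]\label{ft:GV}
Let $P\in\Perv(A)$. The set
\[\cS^i(P)=\{\chi\in T: H^i(A,P\otimes L_\chi)\ne0\}\]
is a finite union of cosets of linear subtori of codimension at least $2|i|$. For a homomorphism $f:A\to B$ of abelian varieties, $Rf_*(P\otimes L_\chi)$ is perverse for most $\chi$.
\end{ft}

Let $T^\circ(K)$ be the complement in $T$ of the sets $\cS^i(Q)$, where $i\ne0$ and $Q$ runs through the simple subquotients of $K_o$. For $\chi\in T^\circ(K)$, the functor $V_\chi$ is exact on subquotients of $K$.

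\begin{lm}\label{lm:push}
Let $P\in\Perv(A)$, and let $f:A\to B$ be a surjection with connected kernel.
\begin{enumerate}
\item If no nonzero subobject of $P$ is supported in a fiber of $f$, then for most $\chi$ the perverse sheaf $Rf_*(P\otimes L_\chi)$ has no nonzero punctual subobject.
\item Let $\dim B=1$. Consider the condition
\begin{equation}\label{eq:star}
H^{-1}(A,P\otimes L_\chi\otimes f^*L_\psi)=0\quad\text{for every character $\psi$ of $\pi_1(B)$.}
\end{equation}
It holds for most $\chi$ if it holds for one $\chi$, or if $P$ has no nonzero negligible subobject. If it holds and $Rf_*(P\otimes L_\chi)$ is perverse, then the latter has no nonzero smooth subobject.
\end{enumerate}
\end{lm}
\begin{proof}
1. The direct images are constructible for a stratification independent of $\chi$. A subobject $\delta_b$ can only occur at its finitely many zero-dimensional strata. Let $i$ be the inclusion of $f^{-1}(b)$. Then
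\[\Hom(\delta_b,Rf_*(P\otimes L_\chi))=H^0(f^{-1}(b),i^!P\otimes L_\chi).\]
By assumption $i^!P\in{}^pD^{\ge1}$. By Fact \ref{ft:GV} on $f^{-1}(b)$, this group vanishes for most $\chi$.

2. The condition fails exactly on the product of $\cS^{-1}(P)$ with a two-dimensional subtorus. This is a finite union of cosets of subtori. It is thin unless it equals $T$, and in that case $\cS^{-1}(P)$ has a component of codimension two. Such a component has the form $\{\chi\cdot h^*\psi\}_\psi$, where $h:A\to A/E$ is the quotient by an elliptic curve. Fact \ref{ft:GV} on $A/E$ gives $Q:=\pH^{-1}Rh_*(P\otimes L_\chi)\ne0$. By \cite[4.2.6.2]{BBD}, the negligible object $h^*Q[1]$ embeds in $P\otimes L_\chi$.

Finally, a nonzero smooth subobject of $Rf_*(P\otimes L_\chi)$ contains some $L_\psi^{-1}[1]$, which contradicts \eqref{eq:star}.
\end{proof}

We need a standard case of the equidistribution of Galois orbits.

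\begin{lm}\label{lm:dense}
Let $S$ be a set of torsion characters that is stable under $\Aut(\C/E)$ for a finitely generated field $E\subset\C$. If $S$ is not thin, then it is dense in $T_c$.
\end{lm}
\begin{proof}
As $S$ is not thin, it contains a sequence $\chi_i$ such that the order of $\chi_i(\lambda)$ tends to infinity for each $\lambda\in\Lambda\setminus\{0\}$. For some $m$, the set $S$ is stable under conjugation over $\Q(\mu_m)$. The mean of the conjugates of a root of unity over $\Q(\mu_m)$ tends to zero as its order grows. By Weyl's criterion, the orbits of the $\chi_i$ equidistribute in $T_c$.
\end{proof}

\subsection{Tannakian groups}
Families modulo negligible families form a neutral Tannakian category under convolution. See \cite[Thm.~13.2]{KW} for a single fiber and \cite{LS,JKLM,CL} for families; the construction is the same for classical and for \'etale sheaves. We represent each object by its unique representative without negligible subobjects or quotients. For $\chi\in T^\circ(K)$, the functor $V_\chi$ is a fiber functor on $\langle K\rangle$. All fiber functors over $\C$ are isomorphic, so we identify objects of $\langle K\rangle$ with representations of $G(K)$. Restricting $K$ to a cover or to the fiber $A$ replaces $G(K)$ by a closed subgroup.

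\begin{ft}\label{ft:tannaka}
\hfill\begin{enumerate}
\item\label{it:red} If $K$ is semisimple, then $\Mon(K,\chi)$ is reductive.
\item\label{it:torus} Let $P\in\Perv(A)$ be semisimple without negligible summands. If $G(P)^\circ$ is a torus, then $P$ is punctual.
\item\label{it:obs} Let $H$ be a closed subgroup of a linear algebraic group $G$, and assume that $H$ is reductive or normal. Then every representation of $H$ embeds in one of $G$. Moreover, $H$ is the pointwise stabilizer of the spaces $W^H$, where $W$ runs through the representations of $G$.
\end{enumerate}
\end{ft}
Part \ref{it:red} follows from the decomposition theorem \cite{Moc07}, as in \cite[Lem.~5.1.1]{Liu}. For Part \ref{it:torus}, Weissauer's theorem \cite{Wei} gives $G([n]_*P)\subset G(P)^\circ$ for some $n\ge1$, and objects of dimension one are skyscrapers by \cite[Prop.~10.1]{KW}. Part \ref{it:obs} says that $H$ is observable \cite[Sec.~2]{Gro}.

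\begin{lm}\label{lm:punctual}
Let $G=G(K)$, $\chi\in T^\circ(K)$ and $M=\Mon(K,\chi)$. Assume that $\chi$ is torsion or that $\cA$ is constant. Let $W\in\langle K\rangle$ be a representation of $G/G^+$. Then $W$ is punctual, and $V_\chi(W)^{\fin}=V_\chi(W')$ for a subobject $W'\subset W$. If $\chi$ is torsion, then $W'$ is isotrivial. In both cases $M^\circ G^+$ is normal in $G$.
\end{lm}
\begin{proof}
The identity component of $G/G^+$ is a torus. So $W$ is semisimple, and it is punctual by Fact \ref{ft:tannaka}(\ref{it:torus}). Thus $W$ is a local system on a subvariety $Y\subset\cA$ that is finite \'etale over $X$. If $\chi$ is torsion, take for $W'$ its largest local subsystem with finite monodromy. If $\cA$ is constant, take the largest $W'$ such that $W'\otimes L_\chi|_Y$ has finite monodromy. The last assertion follows from Fact \ref{ft:tannaka}(\ref{it:obs}), since every closed subgroup of $G/G^+$ is reductive.
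\end{proof}

\section{Constant abelian schemes}
\subsection{Fixed part}
The next lemma is Liu's theorem of the fixed part, with a proof that does not use semisimplicity.

\begin{lm}\label{lm:constfixed}
Let $K$ be a family on $A\times X$, and let $K^c$ be its largest subobject pulled back from $A$. Then $V_\chi(K)^\Gamma=V_\chi(K^c)$ for most $\chi$.
\end{lm}
\begin{proof}
Let $p:A\times X\to A$ be the projection. By \cite[4.2.6.2]{BBD}, $K^c=p^*\,\pH^0(Rp_*K)$. For $\chi\in T^\circ(K)$, the direct image of $K\otimes p^*L_\chi$ on $X$ is a local system in degree zero. Hence
\[V_\chi(K)^\Gamma=H^0(A\times X,K\otimes p^*L_\chi)=H^0(A,Rp_*K\otimes L_\chi).\]
Apply Fact \ref{ft:GV} to the perverse cohomology sheaves of $Rp_*K$. For most $\chi$, the last group is $H^0(A,\pH^0(Rp_*K)\otimes L_\chi)=V_\chi(K^c)$.
\end{proof}

\subsection{Normality}
To exclude only one thin set, we must test a subgroup on a single representation. Jordan's theorem is used for a similar purpose in \cite[Sec.~4]{LS}.

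\begin{lm}\label{lm:group}
Let $N$ be a closed normal subgroup of a complex linear algebraic group $G$. There is a representation $W$ of $G$ with the following property. Let $M\subset N$ be a closed subgroup with $W^M=W^N$, whose image in $G/R_u(G)$ is reductive. Then
\[M\supset N^+,\qquad MN^\circ=N,\qquad M^\circ=(N\cap M^\circ G^+)^\circ.\]
\end{lm}
\begin{proof}
By Fact \ref{ft:tannaka}(\ref{it:obs}), it suffices to list finitely many representations of $N$ in which $M$ and $N$ are required to have the same invariants. Put $R=R_u(N)=N\cap R_u(G)$ and $\bar N=N/R$. The image $\bar M$ of $M$ in $\bar N$ is reductive. So if $E$ is a representation of $\bar N$ and $\End(E)$ is on the list, then $M$ and $N$ stabilize the same subspaces of $E$.

List the regular representation of $N/N^\circ$. This gives $MN^\circ=N$.

List $\End(\Lie\bar N)$. Then $\Lie\bar M$ is an $N$-stable ideal. Let $\mathfrak s$ be the sum of the simple ideals of $\Lie\bar N$ that it does not contain, and suppose $\mathfrak s\ne0$. The image of $M$ in $\GL(\mathfrak s)$ is finite. By Jordan's theorem, its irreducible representations have dimension bounded in terms of $\dim\mathfrak s$. The image of $N$ has an irreducible representation $E_{\mathfrak s}$ of larger dimension. Listing $\End(E_{\mathfrak s})$ for the finitely many possible $\mathfrak s$ gives a contradiction. So $\bar M\supset\bar N^+$.

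Next we obtain $M\supset R$. A closed subgroup of $R$ that surjects onto $R/[R,R]$ equals $R$, so we may assume that $R$ is a vector group. Choose a Levi decomposition $N=R\rtimes H$. Then $c(rh)=r$ defines a cocycle $c:N\to R$. List $\End(R)$, and list $R\oplus\End_N(R)$ with the action
\[n\cdot(v,e)=\bigl(nv+e(c(n)),\,e\bigr).\]
Its $N$-invariants have $e=0$. The subspace $M\cap R$ is $M$-stable, hence $N$-stable. Let $e\in\End_N(R)$ be a projector with this kernel. The cocycle $e\circ c|_M$ factors through the reductive group $\bar M$, so it is a coboundary. Thus $M$ fixes some $(v,e)$. Hence $e=0$ and $M\supset R$. This proves $M\supset N^+$.

Finally, $G^+$ is semisimple modulo its unipotent radical. So its connected normal subgroups are generated by unipotent elements, and $(N\cap G^+)^\circ=N^+$. The last formula follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constant}]
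Write $G$, $C$ and $M$ for $G(K)$, $C(K)$ and $\Mon(K,\chi)$. Since $\Gamma$ acts trivially on objects pulled back from $A$, one has $M\subset C$. For each $W\in\langle K\rangle$, we have $V_\chi(W^c)\subset W^C\subset W^M$. So Lemma \ref{lm:constfixed} gives
\begin{equation}\label{eq:sameinv}
W^M=W^C\quad\text{for most }\chi.
\end{equation}
The image of $M$ in $G/R_u(G)$ is the monodromy group of the semisimplification of $K$, hence reductive. Apply \eqref{eq:sameinv} to the representation given by Lemma \ref{lm:group}. For most $\chi$ we get $M\supset C^+$, $MC^\circ=C$ and $M^\circ=(C\cap M^\circ G^+)^\circ$. The last group is normal in $G$ by Lemma \ref{lm:punctual}. This proves Part 1.

Now impose \eqref{eq:sameinv} also for the countably many irreducible representations of $G/G^+$. Then $MG^+=CG^+$ by Fact \ref{ft:tannaka}(\ref{it:obs}). Hence $M^\circ=C^\circ$, and so $M=C$.
\end{proof}

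\begin{eg}\label{eg:dihedral}
Let $\dim A>0$, $Y=A\setminus A[2]$ and $X=Y/\{\pm1\}$. Let $K$ be the constant sheaf on $Y\subset A\times X$. Then $K_o=\delta_a\oplus\delta_{-a}$ with $a$ of infinite order, so $G(K)$ contains all matrices $\mathrm{diag}(z,z^{-1})$. For torsion $\chi$, the group $\Mon(K,\chi)$ is finite and contains an element exchanging the two lines. This element has infinitely many conjugates, so $\Mon(K,\chi)$ is not normal. In particular, Fact \ref{ft:Liu} does not hold on a nonempty Zariski open set of characters.
\end{eg}

\begin{lm}\label{lm:constiso}
Let $K$ be a non-negligible family on $A\times X$ that is simple on every cover. If the set of torsion $\chi$ with $V_\chi(K)^{\fin}\ne0$ is not thin, then $K$ is isotrivial.
\end{lm}
\begin{proof}
The hypothesis and the conclusion are unaffected by covers and by translation along sections. By Theorem \ref{thm:constant}, for some torsion $\chi$ the group $\Mon(K,\chi)^\circ$ is normal, contains $C(K)^+$, and fixes a nonzero vector. As $K$ is a faithful irreducible representation, $\Mon(K,\chi)$ is finite and $C(K)^+=1$. So $C(K)^\circ$ is a torus.

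By Lemma \ref{lm:punctual}, the determinant of $K$ in $\langle K\rangle$ is a rank one local system on a section $s$. It has finite order, since $\Mon(K,\chi)$ is finite. On a cover, it is trivial and $s$ is divisible by $\dim V_\chi(K)$. After translating $K$, we may thus assume that $G=G(K)$ has determinant one. We may also assume that $G$ does not shrink on further covers. The first paragraph still applies. Put $C=C(K)$.

A faithful representation of $G/G^+$ is a punctual family, and the connected monodromy group of the corresponding local system is a torus. On a cover it is a sum of objects of dimension one. Hence $G/G^+$ is commutative. The connected group $[G,C^\circ]$ therefore lies in $(C\cap G^+)^\circ=C^+=1$. By Schur's lemma $C^\circ$ consists of scalars of determinant one, so $C$ is finite.

The groups $\Mon(K,\chi)$ with $\chi\in T^\circ(K)$ thus have bounded order. As $\Gamma$ is finitely generated, a single cover trivializes all of them. On this cover Lemma \ref{lm:constfixed} gives $K^c\ne0$, so $K=K^c$.
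\end{proof}

\section{Hodge theory on the torus of characters}\label{sec:hodge}
\subsection{Filtrations and jets}
Let $\tilde X$ be the universal cover of $X$, and lift $o$ to it. For $x\in\tilde X$, parallel transport identifies $H_1(\cA_x,\Z)$ with $\Lambda$, and the twisted cohomology of $K_x$ with that of $K_o$.

Replace $L_\chi$ by the tautological local system of free $\cO_T$-modules of rank one. The cohomology of $K_o$ is then a perfect complex on $T$, which we view holomorphically. On $T^\circ(K)$ it is a $\Gamma$-equivariant vector bundle $\cM(K)$ with fibers $V_\chi(K)$. Let $\F$ be the field of meromorphic functions on $T$. Let $\bM(K)$ be the $\F$-vector space of meromorphic sections on $T$ of the zeroth cohomology sheaf. It is an exact functor of $K_o$ that kills negligible objects. Since $T_c$ is maximally totally real, a meromorphic section is determined by its values at the torsion points of a nonempty open subset of $T_c$.

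Each $x\in\tilde X$ gives a subspace $\omega_x=H^0(\cA_x,\Omega^1)$ of $\Lie T=\Lambda_\C^\vee$, which is dual to $\Lambda_x^{-1,0}$. It also identifies $T$ holomorphically with the moduli space $\cA_x^\natural$ of line bundles with flat connection on $\cA_x$. We use the word \emph{$x$-algebraic} for this algebraic structure. Forgetting the connection gives $q_x:T\to\hat\cA_x$. This is a torsor under $\omega_x$, and it is bijective on $T_c$.

\begin{ft}[{\cite{Lau,Rot,Sch}}]\label{ft:FM}
The Fourier--Mukai transform is an equivalence from $D^b_{\mathrm{coh}}(\mathcal D_{\cA_x})$ to $D^b_{\mathrm{coh}}(\cA_x^\natural)$. Let $\FM(K_x)$ be the transform of the regular holonomic module attached to $K_x$. Its analytification is the perfect complex above.
\end{ft}

A \emph{Hodge family} is a family $K$ such that $K[\dim X]$ is the complexification of a graded-polarizable real mixed Hodge module \cite{Sai88,Sai90}. We index weights so that $V_\chi(\gr^W_wK)$ has weight $w$. A twist by a unitary $L_\chi$ is treated as a summand of the real twist by $L_\chi\oplus L_{\bar\chi}$. A complex mixed Hodge structure has Deligne's bigrading $I^{p,q}$, which is functorial and compatible with tensor products. Put $I^p=\bigoplus_qI^{p,q}$, so that $F^a=\bigoplus_{p\ge a}I^p$. The projectors are denoted by $\pr^{p,q}$ and $\pr^p$.

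Let $K$ be a Hodge family, and let $\chi\in T^\circ(K)$ be torsion. The logarithm identifies $\cO_T/\mathfrak m_\chi^{n+1}$ with the Hodge structure $R_n=\bigoplus_{k\le n}\Sym^k\Lambda_\C$. The subspace $F_x^{-k}R_n$ consists of the polynomials of degree at most $k$ along $\omega_x$. Modulo $\mathfrak m_\chi^{n+1}$, the tautological local system is $L_\chi\otimes\Log_n$, where $\Log_n$ is the logarithm variation \cite{HZ,BL}. The latter is admissible, and its Hodge filtration at a point $z$ of the universal cover $\Lambda_\C/F_x^0$ of $\cA_x$ is $e^zF_x^\bullet R_n$. So the space of $n$-jets of $\cM(K)$ at $\chi$ is
\[J^n_\chi=H^0(\cA_x,K_x\otimes L_\chi\otimes\Log_n).\]
By Saito's direct image theorem, these spaces form an admissible variation of mixed Hodge structure on $X_\chi$, compatibly with the $R_n$-module structure. There are exact sequences of variations
\begin{equation}\label{eq:jets}
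0\to\Sym^n\Lambda_\C\otimes V_\chi(K)\to J^n_\chi\to J^{n-1}_\chi\to0.
\end{equation}

\begin{ft}[{\cite{SZ,Sai90}}]\label{ft:fixed}
The invariants of an admissible variation of mixed Hodge structure form a constant subvariation. In particular, if a vector $v$ has finite monodromy orbit, then $\pr_x^{p,q}(v)$ is independent of $x\in\tilde X$.
\end{ft}

The next lemma uses the filtered Fourier--Mukai transform of Popa and Schnell \cite{PS}. Its first part applies to any real mixed Hodge module on $\cA_x$.

\begin{lm}\label{lm:frames}
Let $K$ be a Hodge family and $x\in\tilde X$. The set $\hat\cA_x^\circ=q_x(T_c\cap T^\circ(K))$ is Zariski open. It is covered by Zariski open sets $O$ such that $\FM(K_x)$ is free on $q_x^{-1}(O)$, with an $x$-algebraic basis $(e_i)$ and integers $(p_i)$ having the following properties.
\begin{enumerate}
\item The spans $F_x^p=\langle e_i:p_i\ge p\rangle$ glue to subbundles on $q_x^{-1}(\hat\cA^\circ_x)$. One has $F_x^p/F_x^{p+1}=q_x^*E^p$ for a vector bundle $E^p$ on $\hat\cA_x^\circ$, and the $e_i$ with $p_i=p$ induce the pullback of a basis of $E^p|_O$.
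\item For torsion $\chi\in q_x^{-1}(O)$, one has $F_x^aJ^n_\chi=\bigoplus_i(F_x^{a-p_i}R_n)\,e_i$.
\end{enumerate}
\end{lm}
We call such a basis an \emph{adapted frame} at $x$.
\begin{proof}
Let $(\DR,F^\bullet)$ be the filtered de Rham complex of $K_x$, and let $\cP$ be the Poincar\'e bundle. For unitary $\chi$, strictness gives
\[\dim H^i(\cA_x,K_x\otimes L_\chi)=\sum_p\dim H^i(\cA_x,\gr_F^p\DR\otimes q_x(\chi)).\]
The same holds for the semisimple object $\gr^WK_x$. By semicontinuity, $\hat\cA_x^\circ$ is Zariski open. Over it, the direct image $E^p$ of $\gr^p_F\DR\otimes\cP$ is a vector bundle in degree zero. Let $O\subset\hat\cA^\circ_x$ be an affine open set on which all $E^p$ are free.

The sections of $\FM(K_x)$ on $q_x^{-1}(O)$ are computed by the complex $\DR\otimes\cP\otimes q_{x*}\cO$ on $\cA_x\times O$. Its differential involves the universal connection. The filtration $F^\bullet\DR$ induces the subbundles $F_x^p$, with quotients $q_x^*E^p$. Let $\cO_{\le k}\subset q_{x*}\cO$ be the sheaf of functions of degree at most $k$ on the fibers. The universal connection raises this degree by at most one. Hence
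\[\cF^a=\sum_{k\ge0}F^{a+k}\DR\otimes\cP\otimes\cO_{\le k}\]
is a subcomplex. The filtration induced on it by $F^\bullet\DR$ is finite. Its graded pieces have hypercohomology $H^0(O,E^p\otimes\cO_{\le p-a})$, in degree zero only. So a basis of $E^p|_O$ lifts to elements $e_i\in H^0(\cF^p)$, for which we put $p_i=p$. This gives Part 1.

For $\xi\in\omega_x$ and $\eta\in\bar\omega_x$, multiplication by $e^{\xi(z)}$ identifies the holomorphic line bundles of $\chi e^\eta$ and $\chi e^{\xi+\eta}$. Therefore the image of $\cP\otimes\cO_{\le k}$ in the flat bundle of $L_\chi\otimes\Log_n$ is the Hodge subbundle $F^{-k}$. So $\cF^p$ maps into $F^p$ of the de Rham complex of $K_x\otimes L_\chi\otimes\Log_n$, and the jet of $e_i$ lies in $F_x^{p_i}J^n_\chi$. This gives the inclusion $\supset$ in Part 2. Both sides have the same dimension by \eqref{eq:jets}.
\end{proof}

Complex conjugation $V_\chi(K)\to V_{\bar\chi}(K)$ is an antiholomorphic involution of $\cM(K)$. It carries $F_x$ to a second holomorphic filtration $\bar F_x$. Thus $\bM(K)$ has three filtrations $W$, $F_x$ and $\bar F_x$. Near a torsion point $\chi\in T^\circ(K)$, they are filtrations by subbundles. So are the filtrations induced on $\gr^W$, because $E^p$ is exact on subquotients of $K$. At $\chi$ they give the mixed Hodge structure of $V_\chi(K)$ at $x$. Opposedness is an open condition, and Deligne's bigrading depends algebraically on an opposed triple. We obtain a bigrading
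\[\bM(K)=\bigoplus_{p,q}I_x^{p,q}.\]
Its projectors $\pr_x^{p,q}$ are holomorphic at every torsion point $\chi\in T^\circ(K)$, where they specialize to those of $V_\chi(K)$. An element $\gamma\in\Gamma$ carries all the structures attached to $x$ to those attached to $\gamma x$.

\subsection{Invariant sections}
In this subsection, the generic fiber of $\cA$ is \emph{geometrically simple and not isotrivial}, of dimension $g$. Then $A$ is simple, so $T\setminus T^\circ(K)$ is finite by Fact \ref{ft:GV}. The subspace $\omega_x$ varies with $x$. By \cite[4.1]{Del71}, no nonzero vector of $\Lambda_\C$ has a finite $\Gamma$-orbit. Put
\[\Lambda^{\st}=\bigcap_{x\in\tilde X}\Lambda_x^{-1,0}.\]
This representation of $\Gamma$ is unitary for the polarization. It need not be zero.

Let $K_1,K_2$ be Hodge families. Put $T^\circ=T^\circ(K_1\oplus K_2)$ and $\cE=\cHom(\cM(K_1),\cM(K_2))$. Let $\bE=\Hom_\F(\bM(K_1),\bM(K_2))$ be its space of meromorphic sections. The bigradings, the variations on jets, the sequences \eqref{eq:jets} and the adapted frames pass to $\cE$ and to $\Lambda^{\otimes k}\otimes\cE$ by linear algebra.

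\begin{pp}\label{pp:rigid}
Every $\Gamma$-invariant element $m\in\bE$ is a regular $o$-algebraic section of $\cE$ on $T^\circ$.
\end{pp}

For $f\in\F$, let $\partial_x^nf\in\Sym^n\Lambda_x^{-1,0}\otimes\F$ be the term of degree $n$ in its Taylor expansion along $\omega_x$. For $k\ge0$, write $\deg_xf\le k$ if $\partial_x^{k+1}f=0$. For $k<0$, this notation means $f=0$. In an adapted frame at $x$, write $m=\sum f_ie_i$.

\begin{lm}\label{lm:symbol}
Let $m\in\bE$ be invariant. Let $a\le p$ be integers, and put $n=p-a+1$. Assume that $\deg_xf_i\le p_i-a$ whenever $p_i<p$, for all $x$ and all adapted frames. Then
\[\sigma_x=\sum_{p_i=p}\partial_x^nf_i\otimes\pr_x^p(e_i)\]
is independent of $x$ and of the frame. It is a $\Gamma$-invariant element of $\Sym^n\Lambda^{\st}\otimes\bigcap_xI_x^p$.
\end{lm}
\begin{proof}
Let $\chi\in T^\circ$ be a torsion point in the domain of the frame at which $m$ is holomorphic. We compute the $n$-jet $j^n_\chi m$ modulo $F_x^a$, using Lemma \ref{lm:frames}. The terms with $p_i<p$ lie in $F_x^a$ by assumption. Those with $p_i>p$ lie in $F_x^a$ because $p_i-a\ge n$. For $p_i=p$, the only part of the $n$-jet of $f_i$ of degree greater than $p-a$ along $\omega_x$ is $\partial_x^nf_i(\chi)$. Hence
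\[j^n_\chi m\equiv\sigma_x(\chi)\pmod{F_x^a}.\]
The vector $\sigma_x(\chi)$ lies in $\Sym^n\Lambda_x^{-1,0}\otimes I^p_x$, which is contained in the summand $I_x^{a-1}$ of the jet space. Therefore
\[\sigma_x(\chi)=\pr_x^{a-1}(j^n_\chi m).\]
The jet is $\Gamma_\chi$-invariant, so the right side is independent of $x$ by Fact \ref{ft:fixed}. For any two choices of point and frame, this applies to all torsion points of a dense open subset of $T_c$. So $\sigma_x$ is independent of the choices. It is invariant because $\gamma\sigma_x=\sigma_{\gamma x}$. Intersecting the spaces $\Sym^n\Lambda_x^{-1,0}\otimes I_x^p$ over all $x$ gives the last assertion.
\end{proof}

\begin{lm}\label{lm:unitary}
Let $\rho\subset\bE$ be a finite-dimensional $\Gamma$-stable complex subspace with an invariant Hermitian inner product. Then $\dim_\C\rho\le\dim_\F\bE$.
\end{lm}
\begin{proof}
The kernel of $\rho\otimes_\C\F\to\bE$ defines a subspace of $\rho$ at almost every $\chi\in T_c$. The orthogonal projectors onto these subspaces form a bounded, measurable, equivariant map $T_c\to\End(\rho)$. Its Fourier coefficients are indexed by $\Lambda$. Their norms are square summable and constant on $\Gamma$-orbits. All nonzero orbits are infinite, so the map is constant. The kernel is thus $\rho_0\otimes\F$ for a subspace $\rho_0\subset\rho$. As $\rho$ injects into $\bE$, one has $\rho_0=0$.
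\end{proof}

\begin{lm}\label{lm:nilpotent}
Let $s\in(\Lambda^{\st})^{\otimes k}\otimes\bigcap_xI_x^p$ be invariant, where $I^p_x\subset\bE$. In every adapted frame at every $x$, the coefficients of $s$ along the $e_i$ with $p_i=p$ have $\deg_x$ less than $\dim_\F\bE$.
\end{lm}
\begin{proof}
Identify $I_x^p$ with the space of meromorphic sections of $F_x^p/F_x^{p+1}$, which is a pullback under $q_x$. Differentiation along $\omega_x$ then defines
\[D_x:I_x^p\to\Lambda_x^{-1,0}\otimes I_x^p.\]
Apply Lemma \ref{lm:symbol} to the section $s$ of $\Lambda^{\otimes k}\otimes\cE$, with both integers equal to $p-k$. The hypothesis holds because $s\in F_x^{p-k}$. So $D_xs$ is independent of $x$ and is an invariant element of $(\Lambda^{\st})^{\otimes(k+1)}\otimes\bigcap_xI_x^p$. This can be iterated.

Let $\cI\subset\bigcap_xI_x^p$ be the complex span of the components of all $D_x^js$ with $j\ge0$. It is a union of finite-dimensional unitary representations of $\Gamma$. So $\dim_\C\cI\le\dim_\F\bE$ by Lemma \ref{lm:unitary}. The map $D_x:\cI\to\Lambda^{\st}\otimes\cI$ is independent of $x$, hence $\Gamma$-equivariant. Its components are commuting endomorphisms of $\cI$. Their joint eigenvalues form a finite $\Gamma$-stable subset of $\Lambda^{\st}$, so they vanish. The components are therefore nilpotent, and every product of $\dim_\F\bE$ of them is zero.
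\end{proof}

\begin{proof}[Proof of Proposition \ref{pp:rigid}]
We show by increasing induction on $p$ that the $f_i$ with $p_i=p$ have bounded $\deg_x$, uniformly in $x$ and in the frame. If this is known for $p_i<p$, then the hypothesis of Lemma \ref{lm:symbol} holds for sufficiently negative $a$. Lemma \ref{lm:nilpotent}, applied to $\sigma_x$, bounds the degree of $\partial^n_xf_i$ for $p_i=p$. This completes the induction.

Thus each $f_i$ is a meromorphic section of some vector bundle $\cO_{\le k}$ on the projective variety $\hat\cA_x$. By GAGA it is rational. Hence, for every $x$, the section $m$ is regular and $x$-algebraic on $q_x^{-1}(O)$ for some dense Zariski open set $O$.

Let $\Delta\subset T$ be the closure of the polar divisor of $m|_{T^\circ}$. By the above, for every $x$ it is the preimage of a divisor of $\hat\cA_x$. So it is stable under $\exp\omega_x$. Choose $x$ with $\omega_x\ne\omega_o$. The infinite group $q_o(\exp\omega_x)$ stabilizes the divisor $q_o(\Delta)$. A nonzero effective divisor on the simple abelian variety $\hat A$ has finite stabilizer. So $\Delta$ is empty.
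\end{proof}

\begin{lm}\label{lm:FMfull}
Let $P_1,P_2\in\Perv(A)$. Assume that $P_1$ has no nonzero smooth quotient and that $P_2$ has no nonzero smooth subobject. Let $\Omega\subset A^\natural$ be the complement of a finite set, such that both $\FM(P_i)|_\Omega$ are vector bundles in degree zero. Then
\[\Hom(P_1,P_2)=\Hom(\FM(P_1)|_\Omega,\FM(P_2)|_\Omega).\]
\end{lm}
\begin{proof}
By Fact \ref{ft:FM}, the left side is $H^0(A^\natural,\cF)$ with $\cF=R\cHom(\FM(P_1),\FM(P_2))$. For every $\chi$, the assumptions give $H^i(A,P_1\otimes L_\chi)=0$ for $i\ge g$ and $H^i(A,P_2\otimes L_\chi)=0$ for $i\le-g$. So $\cF$ is locally a complex of free modules in degrees $\ge2-2g$. The variety $A^\natural$ is smooth of dimension $2g$. Hence the local cohomology of $\cF$ at a closed point vanishes in degrees $\le1$, and $H^0(A^\natural,\cF)=H^0(\Omega,\cF)$.
\end{proof}

\subsection{Stationary vectors}
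Let $\cA$ be arbitrary again.
\begin{df}
Let $K$ be a Hodge family, and let $K'\subset K$ be any subfamily, not necessarily a Hodge submodule. A vector $v$ is \emph{stationary} if all $\pr_x^{p,q}(v)$ are independent of $x\in\tilde X$. Let $\St(K')$ be the space of stationary vectors of $\bM(K)$ that lie in $\bM(K')$. For torsion $\chi\in T^\circ(K)$, define $\St_\chi(K')\subset V_\chi(K')$ in the same way.
\end{df}

\begin{lm}\label{lm:semicont}
For every torsion $\chi\in T^\circ(K)$, one has
\[V_\chi(K')^{\fin}\subset\St_\chi(K'),\qquad\dim\St_\chi(K')\ge\dim_\F\St(K').\]
The inequality is an equality at the torsion points of a dense open subset of $T_c$.
\end{lm}
\begin{proof}
The inclusion is Fact \ref{ft:fixed}. Both spaces of stationary vectors are the common kernel of the maps $\pr_x^{p,q}-\pr_o^{p,q}:\cM(K')\to\cM(K)$, which are holomorphic at $\chi$. The rank at $\chi$ of a finite collection of these maps is at most its generic rank. One finite collection defines $\St(K')$, and it has its generic rank on a dense open subset of $T_c$.
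\end{proof}

For a perverse sheaf $P$ on an abelian variety, let $P^{\sm}$ be its largest smooth subobject. Let $\Pi(P)$ be the largest punctual subobject of $P/P^{\sm}$.

\begin{pp}\label{pp:stationary}
Assume that the generic fiber of $\cA$ is geometrically simple and not isotrivial. For every subfamily $K'$ of a Hodge family $K$, one has
\[\dim_\F\St(K')\le\length\Pi(K'_o).\]
\end{pp}
\begin{proof}
The object $K'_o/K'^{\,\sm}_o$ embeds in $K_o/K_o^{\sm}$, and $\bM$ is exact and kills smooth objects. So it suffices to prove $\St(K)\subset\bM(\Pi(K_o))$. The space $\St(K)$ is the direct sum of the $\Gamma$-stable spaces $\St^{p,q}=\bigcap_xI_x^{p,q}$. Fix $p,q$, and put $w=p+q$. Then $\St^{p,q}$ maps isomorphically onto a subspace $\mathbb U$ of $\bM(\gr_w^WK)$.

A polarization of $\gr_w^WK$ and Poincar\'e duality give a $\Gamma$-equivariant pairing $\langle\,,\rangle$ between the fibers of $\cM(\gr_w^WK)$ at $\chi$ and $\chi^{-1}$. For meromorphic sections $u,v$, the function
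\[h(u,v)(\chi)=\bigl\langle u(\chi),\overline{v(\bar\chi^{-1})}\bigr\rangle\]
is meromorphic. At a torsion point of $T^\circ(K)$, the cohomology is concentrated in degree zero and hence primitive. By \cite[Thm.~5.3.1]{Sai88}, the Hodge summands are orthogonal for $h$ there, and $h$ is definite on each of them up to a constant. It follows that
\[\bM(\gr^W_wK)=\mathbb U\oplus\mathbb U^\perp,\qquad \mathbb U\subset F_o^p,\qquad F_o^{p+1}\subset\mathbb U^\perp.\]
Let $e$ be the projector onto $\mathbb U$. Let $m$ be its composite with $\mathbb U\cong\St^{p,q}\subset\bM(K)$. Both $e$ and $m$ are $\Gamma$-invariant.

Let $P$ be the sum of the non-smooth isotypic components of $\gr_w^WK_o$. It underlies a direct summand of this Hodge module. By Proposition \ref{pp:rigid} and Lemma \ref{lm:FMfull}, $e$ comes from an idempotent of $P$, and $m$ comes from a morphism $P\to K_o/K_o^{\sm}$. As $m=me$, it remains to show that every simple summand $Q$ of $eP$ is punctual.

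Apply Part 1 of Lemma \ref{lm:frames} to $P$. The complement of the corresponding open set $\hat A^\circ$ is finite. It is empty if $\dim A=1$, because then $H^{\pm1}(A,P\otimes L_\chi)=0$ for all $\chi$. So it has codimension at least two. The idempotent $e$ has image in $F_o^p$ and kills $F_o^{p+1}$. Thus $\FM(Q)$ is an algebraic direct summand of $q_o^*E^p$ on $q_o^{-1}(\hat A^\circ)$. For $\xi\in\omega_o$, let $\tau_\xi$ be translation by $e^\xi$. Consider the composite
\[\FM(Q)\to q_o^*E^p=\tau_\xi^*q_o^*E^p\to\tau_\xi^*\FM(Q)=\FM(Q\otimes L_{e^\xi}).\]
It is the identity for $\xi=0$, so it is nonzero for small $\xi$. It extends across codimension two to the complement of a finite set. By Lemma \ref{lm:FMfull}, $Q\cong Q\otimes L_{e^\xi}$ for all small $\xi$.

Let $Y$ be a smooth dense open subset of $\Supp Q$ on which $Q$ is a shifted local system, of rank $r$. Taking determinants shows that $L_{e^{r\xi}}|_Y$ is trivial for all small $\xi\in\omega_o$. Hence $H_1(Y,\Z)\to\Lambda$ is zero. A smooth compactification of $Y$ then maps to the universal cover of $A$, so $Y$ is a point.
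\end{proof}

\section{Main results}
\subsection{Degeneration to variations of Hodge structure}
Let $U$ be a smooth connected quasi-projective variety. For $\sigma\in\Aut(\C)$, conjugating the regular connection of a local system $L$ gives a local system $L^\sigma$ on $U^\sigma$. A conjugation-invariant subset $\Sigma\subset\Hom(\pi_1(U),\GL_r(\C))$ is \emph{absolute} if every $\Sigma^\sigma$ is $\bar\Q$-constructible. We call a local system \emph{quasi-unipotent} if its local monodromies at infinity are so.

\begin{ft}\label{ft:NAH}
\hfill\begin{enumerate}
\item\label{it:qu} \textup{(\cite[Thm.~1.11]{BBT})} Quasi-unipotent local systems are Zariski dense in every absolute set.
\item\label{it:flow} \textup{(\cite{Sim,Moc06,Moc07})} Scaling the Higgs field defines an action $L\mapsto L_t$ of $\C^\times$ on semisimple quasi-unipotent local systems. It preserves irreducibility, commutes with pullbacks and tensor products, and fixes local systems with finite monodromy.
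\item\label{it:limit} \textup{(\cite[Ch.~10]{Moc06}, \cite[Thm.~1.12]{BBT})} As $t\to0$, the points $L_t$ of the character variety accumulate at a direct summand of $\bV_\C$, for some quasi-unipotent polarizable real variation of Hodge structure $\bV$.
\item\label{it:coh} \textup{(\cite[Sec.~5.3, Sec.~7.2]{Moc15})} The dimension of $H^i(U,L_t)$ is independent of $t\in\C^\times$.
\end{enumerate}
\end{ft}
We explain how the last two parts follow from the references. For Part \ref{it:limit}, restrict to a finite \'etale cover $U'$ on which the local monodromies are unipotent, and then to a Lefschetz curve in $U'$. On character varieties, the first restriction is finite and the second is a closed immersion. On the curve, the correspondence with Higgs bundles is a homeomorphism \cite[Thm.~1.12]{BBT}. Properness of the Hitchin map gives a limit fixed by $\C^\times$. So the limit exists on $U'$ and is fixed there, which means that it underlies a polarizable complex variation. Add its conjugate and push forward to $U$.

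For Part \ref{it:coh}, take a projective compactification $\bar U$ with normal crossing boundary $D$. The residues of the Higgs field are nilpotent. So the harmonic bundle extends to a bundle $\cQ$ with logarithmic $\lambda$-connection on $\bar U\times\C_\lambda$, which is Deligne's canonical extension at $\lambda=1$. The $*$-extension across $D$ is a mixed twistor module with underlying $\cR$-module $\cR\otimes_{V_0\cR}\cQ(D)$. This tensor product has no higher Tor, because the symbols of a local basis of logarithmic vector fields form a regular sequence. Its de Rham complex is therefore the logarithmic de Rham complex of $\cQ$. By the direct image theorem, the hypercohomology is locally free over $\C_\lambda$. At $\lambda=1$ it is $H^i(U,L)$. At $\lambda=0$ it is the logarithmic Higgs cohomology, whose dimension does not change when the Higgs field is scaled.

\medskip
The following argument with universal extensions is known; compare \cite{DE}.

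\begin{lm}\label{lm:embed}
Let $\bV$ be as in Fact \ref{ft:NAH}(\ref{it:limit}). Let $L$ be an iterated extension of direct summands of $\bV_\C$. Then $L$ embeds in the complexification of an admissible real variation of mixed Hodge structure whose underlying local system is an iterated extension of copies of $\bV$.
\end{lm}
\begin{proof}
By induction, we have $0\to L'\to L\to L''\to0$, where $L''$ is a summand of $\bV_\C$ and $L'\subset\bV'_\C$ with $\bV'$ as required. Put $H=H^1(U,\cHom(\bV,\bV'))$. A bounded complex of mixed Hodge structures is the sum of its shifted cohomology groups. So there is a morphism $H[-1]\to R\Gamma(U,\cHom(\bV,\bV'))$ inducing the identity of $H$. By adjunction for mixed Hodge modules, it gives an extension of admissible variations
\[0\to\bV'\to\mathbb W\to H\otimes\bV\to0\]
whose underlying extension of local systems is the universal one. Hence $L'\to\bV'_\C$ extends to $L\to\mathbb W_\C$. Together with $L\to L''\subset\bV_\C$, this embeds $L$ in $(\mathbb W\oplus\bV)_\C$.
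\end{proof}

\subsection{Fixed part}
\begin{pp}\label{pp:vanish}
Let $K$ be a simple non-negligible family whose support has irreducible fibers. Let $f:\cA\to\cB$ be a surjection of abelian schemes with connected kernel, where the generic fiber of $\cB$ is geometrically simple and not isotrivial. If $\dim f(\Supp K_o)>0$, then $V_\chi(K)^{\fin}=0$ for most torsion $\chi$.
\end{pp}
\begin{proof}
Suppose not. Put $B=\cB_o$ and $d=\dim\Supp K_o$. Write $K$ as the intermediate extension of $L[d]$, where $L$ is an irreducible local system on a smooth affine locally closed subvariety $j:U\to\cA$. Shrink $X$ so that $U$ is a stratum of a stratification of $\cA$ that is locally trivial over $X$. Fix also such a stratification of $\cB$, for which the direct images under $f\circ j$ of all local systems are constructible. For a local system $L'$ on $U$, put
\[K(L')=Rj_*L'[d].\]
As $j$ is affine, this is an exact functor to families. Every nonzero subobject of $K(L')_o$ has support $\Supp K_o$. One has $K\subset K(L)$, and the simple subobjects of $K(L)_o$ are summands of $K_o$. In particular, none of them is negligible.

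\emph{Step 1: an absolute set.} Let $S$ be the set of torsion $\chi\in T^\circ(K(L))$ with $V_\chi(K(L))^{\fin}\ne0$. It is not thin. The representation $L$ is defined over a finitely generated field, so $S$ is dense in $T_c$ by Lemma \ref{lm:dense}.

For each $\chi\in S$, choose a finite index subgroup $\Gamma'_\chi\subset\Gamma_\chi$ fixing a nonzero vector. Let $X'$ be the corresponding cover, and let $W_\chi$ be the direct image of $L_\chi$ under $U\times_XX'\to U$. It has finite monodromy. By the Leray spectral sequence,
\begin{equation}\label{eq:leray}
H^d(U,L'\otimes W_\chi)=V_\chi(K(L'))^{\Gamma'_\chi}\quad\text{whenever }\chi\in T^\circ(K(L')).
\end{equation}
If $\dim B=1$, use Lemma \ref{lm:push} to choose a torsion character $\chi_1$ that satisfies \eqref{eq:star} for $K(L)_o$. Let $\Sigma$ be the set of irreducible local systems $L'$ on $U$, of the same rank as $L$, such that
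\begin{itemize}
\item[(a)] $H^d(U,L'\otimes W_\chi)\ne0$ for all $\chi\in S$;
\item[(b)] if $\dim B=1$, then $H^{d-1}(U_o,L'\otimes L_{\chi_1}\otimes f^*L_\psi)=0$ for all characters $\psi$ of $\pi_1(B)$.
\end{itemize}
Then $L\in\Sigma$. Condition (a) is Zariski closed over $\bar\Q$, and (b) is $\bar\Q$-constructible by Chevalley's theorem. Conjugation by $\sigma$ respects irreducibility, tensor products, pullbacks and finiteness of monodromy. By Deligne's comparison theorem \cite{Del70}, it also preserves the dimension of cohomology. So $\Sigma^\sigma$ is defined by conditions of the same kind, and $\Sigma$ is absolute.

\emph{Step 2: a curve through a Hodge point.} By Fact \ref{ft:NAH}(\ref{it:qu}), $\Sigma$ has a quasi-unipotent point. Its $\C^\times$-orbit lies in $\Sigma$ by Parts \ref{it:flow} and \ref{it:coh} of that Fact, since the action fixes $W_\chi$ and $L_{\chi_1}$ and permutes the $L_\psi$. The Zariski closure $\bar\Sigma$ has closed image in the character variety and is stable under semisimplification. By Part \ref{it:limit}, it contains a summand $L_0$ of some $\bV_\C$.

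Choose a smooth connected affine curve $Z$ and a morphism $Z\to\bar\Sigma$ that sends a point $z_0$ to $L_0$ and a point $z_1$ to some $L_1\in\Sigma$. (If $L$ is itself a summand of such a variation, one can take the constant map and avoid Fact \ref{ft:NAH}.) Let $R$ be the semilocal ring of $Z$ at $\{z_0,z_1\}$, and let $\mathfrak m$ be the ideal of $z_0$. We get a local system $L_R$ of free $R$-modules. Put $L^{(n)}=L_R/\mathfrak m^nL_R$.

For $\chi\in S$, the complex $R\Gamma(U,L_R\otimes W_\chi)$ is perfect and commutes with base change. Condition (a) holds at every point of $Z$, so its $H^d$ has positive rank. By the universal coefficient theorem,
\begin{equation}\label{eq:lower}
\dim H^d(U,L^{(n)}\otimes W_\chi)\ge n\quad\text{for all }\chi\in S,\ n\ge1.
\end{equation}
By Lemma \ref{lm:embed}, $K(L^{(n)})$ embeds in a Hodge family $\mathbf K_n$ whose underlying family is an iterated extension of copies of $K(\bV_\C)$. The set $T^\circ:=T^\circ(\mathbf K_n)=T^\circ(K(\bV_\C))$ is independent of $n$. By \eqref{eq:leray}, \eqref{eq:lower} and Lemma \ref{lm:semicont}, one has $\dim\St_\chi(K(L^{(n)}))\ge n$ on the dense subset $S\cap T^\circ$ of $T_c$. By the same lemma, the generic dimension is at least $n$, and so
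\begin{equation}\label{eq:everywhere}
\dim\St_\chi(K(L^{(n)}))\ge n\quad\text{for \emph{every} torsion }\chi\in T^\circ.
\end{equation}

\emph{Step 3: direct image to $\cB$.} Choose a torsion character $\chi_0\in T^\circ$ such that
\begin{itemize}
\item $Rf_*(Q\otimes L_{\chi_0}^{\pm1})$ is perverse for each simple subquotient $Q$ of $K(\bV_\C\oplus L_1)_o$;
\item $P_1:=Rf_*(K(L_1)_o\otimes L_{\chi_0})$ has no nonzero punctual subobject, and no nonzero smooth subobject if $\dim B=1$.
\end{itemize}
This is possible by Fact \ref{ft:GV}, Lemma \ref{lm:push} and condition (b) for $L_1$.

Over $X_{\chi_0}$, the object $Rf_*(\mathbf K_n\otimes(L_{\chi_0}\oplus L_{\chi_0}^{-1}))$ is a Hodge family on $\cB$. It has the subfamily $P^{(n)}=Rf_*(K(L^{(n)})\otimes L_{\chi_0})$. For most torsion characters $\psi$ of $\pi_1(B)$, one has
\[V_\psi(P^{(n)})=V_{\chi_0\cdot f^*\psi}(K(L^{(n)})),\]
compatibly with the ambient mixed Hodge structures at all $x\in\tilde X$. So \eqref{eq:everywhere} and Lemma \ref{lm:semicont} give $\dim\St(P^{(n)})\ge n$. By Proposition \ref{pp:stationary},
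\begin{equation}\label{eq:long}
\length\Pi(P^{(n)}_o)\ge n\quad\text{for all }n.
\end{equation}

\emph{Step 4: an upper bound.} Let $P_R$ be the complex $Rf_*(Rj_*L_R[d]|_A\otimes L_{\chi_0})$ of $R$-modules on $B$. Its stalks, costalks and vanishing cycles are perfect complexes that commute with base change. Its derived reduction at $z_1$ is $P_1$, and its derived reduction modulo $\mathfrak m^n$ is $P_o^{(n)}$. All these reductions are perverse. Let $P$ be one of them, and let $R'$ be the corresponding quotient of $R$. Then $\Pi(P)$ is supported on the finitely many zero-dimensional strata $b$.

We claim that for each $b$ there is a map $u_b$ of finite free $R$-modules, independent of $R'$, such that
\[\Pi(P)_b=\ker(u_b\otimes R').\]
If $\dim B\ge2$, then $\Ext^i(\delta_b,P^{\sm})=0$ for $i\le1$, so $\Pi(P)_b=H^0(i_b^!P)$. The complex $i_b^!P_R$ is represented by free modules in degrees $\ge0$. Take for $u_b$ its first differential.

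If $\dim B=1$, let $\Psi$ be the stalk of $P_R[-1]$ at a general point, and let $\Phi_b$ be the vanishing cycles at $b$. These are free $R$-modules. After choosing paths, we have maps $\mathrm{can}_b:\Psi\to\Phi_b$ and $\mathrm{var}_b:\Phi_b\to\Psi$. The subobject $P^{\sm}$ corresponds to the common kernel in $\Psi\otimes R'$ of the maps $\mathrm{can}_{b'}\circ\gamma$. Here $b'$ runs through the zero-dimensional strata, and $\gamma$ through the fundamental group of their complement. Hence $\Pi(P)_b$ is the common kernel in $\Phi_b\otimes R'$ of the maps $\mathrm{can}_{b'}\circ\gamma\circ\mathrm{var}_b$. As $R$ is Noetherian, finitely many of these maps generate the others over $R$. Take them as the components of $u_b$. The claim is proved.

By the choice of $\chi_0$, one has $\Pi(P_1)=0$ in both cases. So each $u_b$ is injective at $z_1$, hence injective. By the theory of elementary divisors, the dimension of $\ker(u_b\otimes R/\mathfrak m^n)$ is bounded independently of $n$. This contradicts \eqref{eq:long}.
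\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
For torsion $\chi$, translation by a section $s$ twists $V_\chi$ by $s^*L_\chi$, which has finite order. So isotrivial families have finite monodromy. For negligible families, $V_\chi$ vanishes for most $\chi$. It therefore suffices to show that a simple non-negligible family $K$ is isotrivial if the set of torsion $\chi$ with $V_\chi(K)^{\fin}\ne0$ is not thin.

On a Galois cover, the simple summands of $K$ are conjugate. One of them satisfies the same hypothesis, and if it is isotrivial then so is $K$. We may thus assume that $K$ is simple on every cover. Then its support has irreducible fibers. We may also assume that $A_0\times X\subset\cA$, and that the quotient $\cA'=\cA/(A_0\times X)$ is isogenous to a product of abelian schemes with geometrically simple generic fibers. None of these is isotrivial, by the definition of $A_0$.

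Suppose that the image of $\Supp K_o$ in $A/A_0$ has positive dimension. Then so has its image in one of these factors $\cB$. After changing $\cB$ by an isogeny, $\cA\to\cB$ has connected kernel. This contradicts Proposition \ref{pp:vanish}.

So the image of $\Supp K$ in $\cA'$ is a section. On a cover, it lifts to a section of $\cA$. After translation, $K$ is a family on $A_0\times X$. Restriction of characters from $A$ to $A_0$ is a surjection of tori, so preimages of thin sets are thin. Lemma \ref{lm:constiso} now shows that $K$ is isotrivial.
\end{proof}

\begin{eg}\label{eg:invariants}
Let $\cA$ be the universal elliptic curve with full level $4$ structure. Let $K=\delta_s$, where $s=\lambda/2$ is a section of order two. An element $\gamma\in\Gamma_\chi$ acts on the line $V_\chi(K)$ by the sign $\chi((\gamma\lambda-\lambda)/2)$. This action is trivial if $\chi$ has odd order. Suppose that the order $n$ of $\chi$ is divisible by $4$. Choose $u\in\Lambda$ with $\chi(u)^{n/2}=-1$ and with odd intersection number $(\lambda\cdot u)$. Then the transvection $v\mapsto v+n(v\cdot u)u$ acts by $-1$. Neither set of characters is thin. So no subobject of $K$ computes $V_\chi(K)^{\Gamma_\chi}$ for most torsion $\chi$.
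\end{eg}

\subsection{Normality}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $G=G(K)$, $N=N(K)$ and $M=\Mon(K,\chi)^\circ$, where $\chi\in T^\circ(K)$ is torsion. The group $G$ is reductive, so all objects of $\langle K\rangle$ are represented by semisimple families. The group $M$ is reductive by Fact \ref{ft:tannaka}(\ref{it:red}). It lies in $N$, because isotrivial objects have finite monodromy.

Let $W$ be the representation given by Lemma \ref{lm:group}. By Theorem \ref{thm:fixed}, for most torsion $\chi$ one has
\[W^M=V_\chi(W^{\iso})\subset W^N\subset W^M.\]
Hence $MN^\circ=N$ and $M=(N\cap MG^+)^\circ$. By Lemma \ref{lm:punctual}, $M$ and $N$ have the same invariants in every representation of $G/G^+$, with no further condition on $\chi$. So $MG^+=NG^+$ by Fact \ref{ft:tannaka}(\ref{it:obs}). It follows that $M=N^\circ=N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:big}]
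1. If $A_0=0$, then the fibers of isotrivial objects are sums of skyscrapers. So $G(K_o)$ acts on them through a commutative group, and $G^*\subset N(K)$.

2. Since $o$ is very general, $G(K_o)$ is the group of the geometric generic fiber. It is normal in $G(K)$ by \cite[Lem.~2.8]{LS} or \cite[Thm.~4.3]{JKLM}. So $G(K)^\circ$ acts on $G^*$ by inner automorphisms, and Schur's lemma gives $G(K)^\circ\subset\C^\times\cdot G^*$. The local system $V_\chi(K)$ is a summand of the cohomology of a family of \'etale covers of the fibers of $Y$. Hence $N(K)=\Mon(K,\chi)^\circ$ is semisimple by \cite[4.2.9]{Del71}. It is therefore a connected normal subgroup of $G^*$. If it were trivial, $K$ would be isotrivial by Theorem \ref{thm:fixed}, contrary to the assumption on $Y$. So $N(K)=G^*$.
\end{proof}

\begin{thebibliography}{JKLM}
\bibitem[And]{And} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).
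\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, O. Gabber, \emph{Faisceaux pervers}, Ast\'erisque 100.
\bibitem[BBT]{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman, The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms, arXiv:2408.16441.
\bibitem[BL]{BL} A. Beilinson, A. Levin, The elliptic polylogarithm, in \emph{Motives}, Proc. Sympos. Pure Math. 55 (1994).
\bibitem[CL]{CL} A. Cadoret, H. Liu, Variation of Tannaka groups of perverse sheaves in family, arXiv:2505.01716.
\bibitem[DE]{DE} M. D'Addezio, H. Esnault, On the universal extensions in Tannakian categories, \emph{Int. Math. Res. Not.} (2022).
\bibitem[Del70]{Del70} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163 (1970).
\bibitem[Del71]{Del71} P. Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971).
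\bibitem[EFW]{EFW} A. Eskin, S. Filip, A. Wright, The algebraic hull of the Kontsevich--Zorich cocycle, \emph{Ann. of Math.} 188 (2018).
\bibitem[ES]{ES} P. Eyssidieux, C. Simpson, Variations of mixed Hodge structure attached to the deformation theory of a complex variation of Hodge structures, \emph{J. Eur. Math. Soc.} 13 (2011).
\bibitem[Gro]{Gro} F. Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. 1673 (1997).
\bibitem[HZ]{HZ} R. Hain, S. Zucker, Unipotent variations of mixed Hodge structure, \emph{Invent. Math.} 88 (1987).
\bibitem[JKLM]{JKLM} A. Javanpeykar, T. Kr\"amer, C. Lehn, M. Maculan, The monodromy of families of subvarieties on abelian varieties, arXiv:2210.05166.
\bibitem[KLM]{KLM} T. Kr\"amer, D. Litt, M. Maculan, $E_6$-local systems from cubic threefolds, arXiv:2604.20970.
\bibitem[Kra]{Kra} T. Kr\"amer, Cubic threefolds, Fano surfaces and the monodromy of the Gauss map, \emph{Manuscripta Math.} 149 (2016).
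\bibitem[KW]{KW} T. Kr\"amer, R. Weissauer, Vanishing theorems for constructible sheaves on abelian varieties, \emph{J. Algebraic Geom.} 24 (2015).
\bibitem[Lau]{Lau} G. Laumon, Transformation de Fourier g\'en\'eralis\'ee, arXiv:alg-geom/9603004.
\bibitem[Laur]{Laur} M. Laurent, \'Equations diophantiennes exponentielles, \emph{Invent. Math.} 78 (1984).
\bibitem[Liu]{Liu} H. Liu, Normality of monodromy group in generic convolution group, arXiv:2501.14052.
\bibitem[LLS]{LLS} A. Landesman, D. Litt, W. Sawin, Big monodromy for higher Prym representations, \emph{Geom. Topol.} 29 (2025).
\bibitem[LS]{LS} B. Lawrence, W. Sawin, The Shafarevich conjecture for hypersurfaces in abelian varieties, arXiv:2004.09046.
\bibitem[Moc06]{Moc06} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).
\bibitem[Moc07]{Moc07} T. Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. 185 (2007).
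\bibitem[Moc15]{Moc15} T. Mochizuki, \emph{Mixed twistor $\mathcal D$-modules}, Lecture Notes in Math. 2125 (2015).
\bibitem[PS]{PS} M. Popa, C. Schnell, Generic vanishing theory via mixed Hodge modules, \emph{Forum Math. Sigma} 1 (2013).
\bibitem[Rot]{Rot} M. Rothstein, Sheaves with connection on abelian varieties, \emph{Duke Math. J.} 84 (1996).
\bibitem[Sai88]{Sai88} M. Saito, Modules de Hodge polarisables, \emph{Publ. RIMS} 24 (1988).
\bibitem[Sai90]{Sai90} M. Saito, Mixed Hodge modules, \emph{Publ. RIMS} 26 (1990).
\bibitem[Sch]{Sch} C. Schnell, Holonomic $\mathcal D$-modules on abelian varieties, \emph{Publ. Math. IH\'ES} 121 (2015).
\bibitem[Sim]{Sim} C. Simpson, Harmonic bundles on noncompact curves, \emph{J. Amer. Math. Soc.} 3 (1990).
\bibitem[SZ]{SZ} J. Steenbrink, S. Zucker, Variation of mixed Hodge structure I, \emph{Invent. Math.} 80 (1985).
\bibitem[Wei]{Wei} R. Weissauer, Why certain Tannaka groups attached to abelian varieties are almost connected, arXiv:1207.4039.
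\end{thebibliography}
\end{document}
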